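\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}

\newcommand{\Ps}{{\mathbf{P}}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\phi}{\varphi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\chr}{char}

\begin{document}
\title[Mordell-Weil rank and Frobenius]{Cuspidal plane curves, Frobenius and a uniform bound on the MW-rank}
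\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the elliptic threefold $y^2=x^3+f$ has Mordell-Weil rank at most $38$ whenever $f$ defines a reduced plane curve of degree $6k$ whose singular points are nodes and ordinary cusps. This holds for every $k$ and in every characteristic other than $2$ and $3$. In characteristic zero the bound is $24$, and all simple singularities may be allowed. Kloosterman's bound, which concerns complex curves, grows like $5.34k$.

We first show that rank $2r$ requires at least $12k^2r/(r+1)$ cusps. We then show that in characteristic $p\geq 5$, where the Bogomolov--Miyaoka--Yau inequality is not available, a curve of degree $d$ with nodes and cusps has fewer than $0.317d^2$ cusps.
\end{abstract}

\maketitle

\section{Introduction}\label{secInt}
Fix an algebraically closed field $K$ with $\chr K\neq 2,3$ and write $S=K[z_0,z_1,z_2]$. Let $f\in S_{6k}$ be square-free, and let $C\subset \Ps^2$ be the curve of degree $d=6k$ which it defines. The curve need not be irreducible. We call $C$ \emph{cuspidal} if each of its singular points is a node or an ordinary cusp, and in that case $\kappa$ denotes the number of cusps.

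The hypersurface
\[ y^2=x^3+f \]
in $\Ps(2k,3k,1,1,1)$ is birational to an elliptic fibration $\pi$ over the plane. Its rational sections form the Mordell-Weil group $\MW(\pi)$. Suppose that $K=\C$ and that $C$ has only simple singularities. Then $\rank\MW(\pi)$ is twice the exponent of $t^2-t+1$ in the Alexander polynomial of $C$, see \cite{CogLib} and \cite[Theorem 1.1]{KloTor}.

We show that this rank is bounded by a constant which depends neither on $k$ nor on $K$. More precisely, Theorem~\ref{mainThm} states that
\begin{equation}\label{rnkbnd}
\rank\MW(\pi)\leq
\begin{cases}
38 & \text{if $C$ is cuspidal and $\chr K\geq 5$,}\\
24 & \text{if $C$ has simple singularities and $\chr K=0$.}
\end{cases}
\end{equation}

The earlier bounds that we know of are linear in $k$. Over $\C$, Cogolludo and Libgober \cite{CogLib} obtained $10k-2$ by restricting $\pi$ to a line; restriction to curves is also the method of the recent paper \cite{GMPSW}. For complex cuspidal curves Kloosterman \cite[Theorem 5.2]{Klo} lowered this to about $5.34k$, using the minimal resolution of the ideal of the cusps. In positive characteristic a line gives only $12k-4$. On the line itself nothing better is true, since for $6k=p+1$ the curve $y^2=x^3+t^{6k}+1$ has rank $12k-4$ over $\overline{\mathbf{F}}_p(t)$ \cite{Shioda}.

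For cuspidal curves, (\ref{rnkbnd}) comes from estimating $\kappa$ from both sides. If the rank is $2r$, then in every characteristic
\begin{equation}\label{lowbnd} \kappa\geq \frac{r}{r+1}\cdot\frac{d^2}{3}=\frac{12r}{r+1}\,k^2.\end{equation}
Kloosterman \cite{Klo} proved a lower bound with leading term $6k^2$, and predicted that the coefficient of $k^2$ should grow with $r$. Inequality (\ref{lowbnd}) confirms this, and over $\C$ it is sharp for $r\leq 3$ and all $k$.

The Pl\"ucker bound $\kappa\leq d(d-1)/3$ is just too weak to make $r$ bounded: we need $\kappa\leq cd^2$ with a constant $c<1/3$. Over $\C$ such a constant is provided by Langer's orbifold version \cite{Langer} of the Bogomolov--Miyaoka--Yau inequality. The latter inequality is false in positive characteristic (see, e.g., \cite{Easton}). We prove by a different method that
\begin{equation}\label{upbnd} \kappa<0.317\,d^2 \qquad\text{if } \chr K\geq 5.\end{equation}
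We have not determined the optimal constants in (\ref{rnkbnd}), and we do not expect $38$ or $24$ to be attained. For comparison, \cite{CogLib} contains a complex cuspidal curve of degree $12$ with rank $8$.

The idea behind (\ref{lowbnd}) is as follows. As in \cite{CogLib}, a section of $\pi$ is a map from the cyclic sextuple plane branched along $C$ to an elliptic curve, and each cusp gives a linear form on $\MW(\pi)$. The Hodge index theorem compares the second and the fourth moment of these linear forms, and we average this comparison over $\MW(\pi)\otimes\R$. For (\ref{upbnd}) we study the syzygies of
\[ \Big(\frac{\partial f}{\partial z_0}\Big)^q,\quad \Big(\frac{\partial f}{\partial z_1}\Big)^q,\quad f^{\lceil q/4\rceil},\]
where $q$ is a large power of the characteristic. Too many cusps would force a syzygy of low degree, and a Wronskian computation rules this out.

Several of these ideas have precedents. Relations between the height of a section and the second and fourth moments of its local invariants are known for elliptic Calabi--Yau threefolds as anomaly equations \cite{MorPar}. Park and Taylor \cite{ParTay} used those equations to bound the rank in that setting. Our averaging step is the argument behind Welch's inequality \cite{Welch}. Syzygies of three powers in characteristic $p$ were studied by Han and Monsky \cite{HanMon}, and Monsky \cite{Mon} controlled them by means of Mason's theorem. That work concerns binary forms. The ratio $1/4$ of our exponents plays the role of the coefficient of the boundary divisor in \cite{Langer}.

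Section~\ref{secMW} contains the proof of (\ref{lowbnd}), in a form which covers simple singularities in characteristic zero. Section~\ref{secSyz} is independent of it and contains the proof of (\ref{upbnd}). In Section~\ref{secBnd} we deduce (\ref{rnkbnd}).

\section{MW-rank and the number of cusps}\label{secMW}
Throughout this section we assume either that $C$ is cuspidal, or that $\chr K=0$ and $C$ has only simple singularities. At a singular point $P$ there are then formal coordinates $u,v$ in which $C$ is defined by one of the polynomials $g$ below. We give $u,v$ the coprime weights $a,b$ for which $g$ is homogeneous, and we denote the weighted degree of $g$ by $e$.
\[
\begin{array}{c|c|c|c|c|c}
 & A_n & D_n & E_6 & E_7 & E_8\\ \hline
g & v^2-u^{n+1} & uv^2-u^{n-1} & v^4-u^3 & u^3-uv^3 & v^5-u^3\\
e & \lcm(2,n+1) & 2(n-1)/\gcd(2,n) & 12 & 9 & 15
\end{array}
\]

\begin{definition}
Put $n_P=n$ if $P$ is of type $A_{3n-1}$, put $n_P=2$ if $P$ is of type $E_6$, and put $n_P=0$ otherwise. Let $\Sigma=\{P\mid n_P>0\}$ and $\nu=\sum_P n_P$. For a cuspidal curve we have $\nu=\kappa$.
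\end{definition}

Consider the normal surface $w^6=f$ in $\Ps(k,1,1,1)$, on which $G=\mu_6$ acts by multiplication on $w$. Over $P$ it has the singularity $w^6=g$, which is weighted homogeneous if $w$ has weight $e/6$. The weighted blow-up of this point has the smooth irreducible exceptional curve
\[ E_P=\Proj K[u,v,w]/(w^6-g).\]
Only cyclic quotient singularities remain, and these are resolved by chains of rational curves \cite{OrlWag}. For nodes and cusps this description is also valid in characteristic $p\geq5$: over a node the singularity is of type $A_5$, and over a cusp the weighted blow-up is already smooth.

Let $X$ be the resulting smooth projective surface. The action of $G$ lifts to $X$. Let $H$ be the pull-back of a line, so that $H^2=6$. The divisor of $w$ gives
\begin{equation}\label{eqnDiv} kH\sim R+\sum_P D_P,\end{equation}
where $R$ is the reduced strict transform of $C$ and $D_P$ is supported over $P$. The curve $R$ is fixed pointwise by $G$.

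Let $E$ be the elliptic curve $y^2=x^3+1$, with origin $O$. We let $\zeta\in G$ act on $E$ by $(x,y)\mapsto(\zeta^{-2}x,\zeta^{-3}y)$. A generator $\rho$ of $G$ has $O$ as its only fixed point. It generates a subring $\Z[\rho]$ of $\End(E)$, which we identify with the Eisenstein integers in $\C$. We start with a standard description of the sections, cf.\ \cite{CogLib}.

\begin{lemma}\label{lemMaps}
The group $\MW(\pi)$ is isomorphic to the group of $G$-equivariant morphisms $\phi:X\to E$. Each such morphism maps $R$ to $O$. Moreover, $\MW(\pi)$ is a free $\Z[\rho]$-module of finite rank.
\end{lemma}
\begin{proof}
Over $K(X)$ the substitution $(x,y)\mapsto(x/w^2,y/w^3)$ identifies the generic fiber of $\pi$ with $E$. The points defined over $K(\Ps^2)=K(X)^G$ correspond to the equivariant rational maps from $X$ to $E$. These are morphisms, because $X$ is smooth. They send fixed points to fixed points, hence $R$ to $O$. Choosing a base point on $R$ we can therefore embed $\MW(\pi)$ in the finitely generated torsion-free $\Z[\rho]$-module $\Hom(\Alb X,E)$.
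\end{proof}

For $\phi\in\MW(\pi)$ let $L_\phi$ be the class of $\phi^*\cO_E(O)$. Then $L_\phi^2=0$ and $L_\phi\cdot R=0$. Furthermore $L_\phi$ has degree zero on every rational curve.

\begin{lemma}\label{lemLocal}
Let $P$ be a singular point of $C$.
\begin{enumerate}
\item If $P\notin\Sigma$ then $L_\phi\cdot D_P=0$ for all $\phi\in \MW(\pi)$.
\item If $P\in\Sigma$ then $D_P^2=-n_P$, and there is a $\Z[\rho]$-linear map $\lambda_P:\MW(\pi)\to\C$ such that $L_\phi\cdot D_P=|\lambda_P(\phi)|^2$ for all $\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
All components of $D_P$ other than $E_P$ are rational. Hence $L_\phi\cdot D_P$ is a fixed positive multiple of the degree of the equivariant map $\phi|_{E_P}$. The function field of $E_P$ is generated by the Laurent monomials in $u,v,w$ of weight zero.

Suppose that $6\nmid e$. In each of these monomials the exponent of $w$ is divisible by $6/\gcd(6,e)$, so a nontrivial element of $G$ acts trivially on $E_P$. This element has finitely many fixed points on $E$, and therefore $\phi|_{E_P}$ is constant. The only points outside $\Sigma$ with $6\mid e$ are those of type $D_n$ with $n\equiv1\bmod 6$. For such a point $K(E_P)$ is generated by $\tau=v^2/u^{n-2}$ and $\xi=w/u^{(n-1)/6}$. Since $\xi^6=\tau-1$, the curve $E_P$ is rational. This proves (1).

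Let $P\in\Sigma$. Then $6\mid e$, and $w$ vanishes to order $e/6$ along $E_P$. The curve $C$ has $e/ab$ branches at $P$. Each branch gives one point of $E_P$ with $w=0$ and $uv\neq0$. As $\gcd(a,b)=1$, the weighted blow-up is smooth at these points, and $R$ meets $E_P$ transversally there. These are all the points of $R$ over $P$. Intersecting (\ref{eqnDiv}) with $D_P$ we find
\[ D_P^2=-D_P\cdot R=-\frac{e^2}{6ab}=-n_P.\]

It remains to check that the equivariant maps $E_P\to E$ form a free $\Z[\rho]$-module of rank at most one. Indeed, if $\psi$ is a generator, then $\deg(\beta\psi)=|\beta|^2\deg\psi$ for $\beta\in\Z[\rho]$, and this yields $\lambda_P$. Since $G$ has a fixed point on $E_P$, this module is the module of equivariant homomorphisms from the Jacobian of $E_P$ to $E$. In particular it is free.

If $P$ is of type $A_{3n-1}$ with $n$ odd, then $(u^n/w^2,v/w^3)$ is an equivariant isomorphism $E_P\to E$. For type $E_6$ the same holds for $(u/w^2,v^2/w^3)$. In these cases the module is the centralizer of $\rho$ in $\End(E)$. This centralizer equals $\Z[\rho]$ even if $E$ is supersingular, because a quadratic subfield of a quaternion algebra is its own centralizer. If $P$ is of type $A_{3n-1}$ with $n$ even, then $\chr K=0$ and $E_P$ is the genus two curve $y^2=x^6+1$, where $x=u^{n/2}/w$ and $y=v/w^3$. The group $G$ acts on $dx/y$ and $x\,dx/y$ by different characters. So the Jacobian admits no equivariant surjection onto $E^2$, and the rank is at most one.
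\end{proof}

\begin{proposition}\label{prpLower}
If $\rank\MW(\pi)=2r$ then
\[ \nu\geq\frac{12r}{r+1}\,k^2=\frac{r}{r+1}\cdot\frac{d^2}{3}.\]
\end{proposition}
\begin{proof}
We may assume that $r>0$. Let $\phi\in\MW(\pi)$. By (\ref{eqnDiv}) and Lemma~\ref{lemLocal},
\[ k\,L_\phi\cdot H=\sum_{P\in\Sigma}|\lambda_P(\phi)|^2=:h(\phi).\]
The classes $H$ and $D_P$, for $P\in \Sigma$, are mutually orthogonal. By the Hodge index theorem, the component of $L_\phi$ orthogonal to all of them has non-positive square. Hence
\[ 0=L_\phi^2\leq\frac{(L_\phi\cdot H)^2}{6}-\sum_{P\in\Sigma}\frac{(L_\phi\cdot D_P)^2}{n_P},\]
that is,
\begin{equation}\label{eqnMoments} 6k^2\sum_{P\in\Sigma}\frac{|\lambda_P(\phi)|^4}{n_P}\leq h(\phi)^2.\end{equation}

Let $V=\MW(\pi)\otimes_\Z\R$. This is a complex vector space of dimension $r$, and the $\lambda_P$ extend to $\C$-linear forms on $V$. Both sides of (\ref{eqnMoments}) are homogeneous of degree four. So (\ref{eqnMoments}) holds on $\MW(\pi)\otimes\Q$, and by continuity on $V$.

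A nonzero $\phi\in\MW(\pi)$ is not constant. It does not contract the general curve in $|H|$, so $h(\phi)>0$. The form $h$ is positive semi-definite and takes integer values on $\MW(\pi)$, so its kernel is defined over $\Q$. Therefore $h$ is a positive definite Hermitian form on $V$.

Choose coordinates on $V$ that are orthonormal for $h$. Let $\phi\in V$ be a random vector whose coordinates are independent standard complex Gaussians. Then $h(\phi)$ has mean $r$ and $h(\phi)^2$ has mean $r(r+1)$. If $c_P$ is the mean of $|\lambda_P(\phi)|^2$, then $|\lambda_P(\phi)|^4$ has mean $2c_P^2$. Taking means in the definition of $h$ and in (\ref{eqnMoments}) gives
\[ \sum_{P\in\Sigma}c_P=r,\qquad 12k^2\sum_{P\in\Sigma}\frac{c_P^2}{n_P}\leq r(r+1).\]
By the Cauchy--Schwarz inequality we have $r^2\leq\nu\sum c_P^2/n_P$, and the result follows.
\end{proof}

\begin{remark}
Complex sextics with six cusps on a conic, with eight cusps and with nine cusps give rank $2$, $4$ and $6$, respectively (see \cite[Section 1]{KloTor}). Pull these curves back under a general map $\Ps^2\to\Ps^2$ given by forms of degree $k$. This multiplies $\kappa$ by $k^2$ and does not decrease the rank. Thus Proposition~\ref{prpLower} is sharp for $r\leq3$ and every $k$. For $r=4$ and $k=2$ it gives $\kappa\geq39$, and the example of rank $8$ in \cite{CogLib} has exactly $39$ cusps.
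\end{remark}

\section{Syzygies of Frobenius powers}\label{secSyz}
In this section $\chr K=p\geq5$, and the degree $d$ of $f$ is arbitrary. Up to Proposition~\ref{prpUpper} we assume that $C=Z(f)$ is an \emph{irreducible} cuspidal curve with $\kappa\geq1$.

Choose coordinates such that the line $z_2=0$ meets $C$ transversally. Write $\partial_l=\partial/\partial z_l$ and $f_l=\partial_lf$. The line $z_2=0$ is not tangent to $C$, so $f_0$ and $f_1$ have no common zero on the smooth part of $C$. The singular points lie in the chart $z_2\neq0$. Hence in formal coordinates the ideal $(f,f_0,f_1)$ equals
\[ (u,v)\ \text{ at a node } uv=0,\qquad (u^2,v)\ \text{ at a cusp } v^2=u^3.\]
The image of $(u^2,v)$ in the local ring $K[[t^2,t^3]]$ of the cusp is $(t^3,t^4)$. This ideal is not principal, so $f$ divides neither $f_0$ nor $f_1$. Applying Bezout's theorem to $f$ and $f_0$ we get
\begin{equation}\label{eqnPlu} 3\kappa\leq d(d-1).\end{equation}

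\begin{lemma}\label{lemJac}
Let $A,B\in S_n$, not both zero, be such that $f$ divides $Af_0+Bf_1$. Then $n\geq\frac23(d-1)$.
\end{lemma}
\begin{proof}
We may assume that $n<d$. Then $\theta=B/f_0=-A/f_1$ is a nonzero rational section of the pull-back of $\cO(n-d+1)$ to the normalization of $C$. Locally, $\theta$ multiplies the ideal $(f_0,f_1)\cO_C$ into $\cO_C$. In particular it is regular over the smooth points.

At a node, $\theta u$ is an element of the local ring which vanishes on the branch $u=0$. Hence it vanishes at the node, and $\theta$ is regular on the branch $v=0$. By symmetry it is regular on the other branch. At a cusp, $\theta t^3$ and $\theta t^4$ both lie in $K[[t^2,t^3]]$. This ring has no element of order one, so $\theta$ has at most a simple pole.

Counting degrees we obtain $d(n-d+1)\geq-\kappa$. Now apply (\ref{eqnPlu}).
\end{proof}

\begin{proposition}\label{prpGap}
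Let $q$ be a power of $p$ and let $j\geq q/4$ be an integer. Let $A,B\in S_m$, not both zero, be such that $f^j$ divides $Af_0^q+Bf_1^q$. Then
\[ 2m\geq\frac{qd}{4}-\frac{qd}{60}.\]
\end{proposition}
\begin{proof}
Let $\gamma=\gcd(A,B)$, and let $s$ be the largest divisor of $q$ for which $A/\gamma$ and $B/\gamma$ are both $s$-th powers. Write
\[ A=\gamma A_0^s,\quad B=\gamma B_0^s,\quad q=sQ,\quad F=A_0f_0^Q+B_0f_1^Q,\]
with $A_0,B_0\in S_n$ coprime. Then $m=\deg\gamma+sn$, and $f^j$ divides $\gamma F^s$.

Suppose first that $Q=1$. If $f\nmid F$ then $f^j\mid\gamma$, so $m\geq qd/4$. If $f\mid F$ then Lemma~\ref{lemJac} gives $m\geq\frac23q(d-1)\geq qd/3$. Both bounds are stronger than required.

From now on let $Q\geq p$. Consider the Wronskians
\[ W_l=A_0\,\partial_lB_0-B_0\,\partial_lA_0\in S_{2n-1},\qquad l=0,1,2.\]
We claim that $(W_0,W_1)\neq(0,0)$. Otherwise Euler's relation $\sum z_lW_l=0$ gives $W_2=0$ as well. Since $A_0$ and $B_0$ are coprime, each of them then divides its own partial derivatives, so these derivatives vanish. Thus $A_0$ and $B_0$ are $p$-th powers, contrary to the choice of $s$.

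As $p\mid Q$, the forms $f_0^Q$ and $f_1^Q$ have zero derivatives. Therefore
\begin{equation}\label{eqnWr} W_l\,f_1^Q=A_0\,\partial_lF-F\,\partial_lA_0.\end{equation}
In particular $F\neq0$. Write $F=f^iF'$ with $f\nmid F'$. We show next that
\begin{equation}\label{eqnDeg} 2n\geq\Big(i-\frac13\Big)d.\end{equation}
This is clear for $i=0$, so let $i\geq1$. By (\ref{eqnWr}) and $f\nmid f_1$ we have $W_l=f^{i-1}U_l$ for forms $U_l$ satisfying
\[ U_l\,f_1^Q\equiv iA_0F'f_l\pmod f.\]
It follows that $f$ divides $U_1f_0-U_0f_1$. Since $(U_0,U_1)\neq(0,0)$, Lemma~\ref{lemJac} yields $2n-1-(i-1)d\geq\frac23(d-1)$. This implies (\ref{eqnDeg}).

The form $\gamma$ is divisible by $f^{\max(0,j-si)}$. Together with (\ref{eqnDeg}) this gives
\[ 2m\geq sd\left(2\max\Big(0,\frac Q4-i\Big)+i-\frac13\right)=\frac{qd}4+sd\left(\Big|\frac Q4-i\Big|-\frac13\right).\]
Now $Q$ is odd, so $|Q/4-i|\geq1/4$ and $2m\geq qd/4-sd/12$. Finally, $s\leq q/p\leq q/5$.
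\end{proof}

To turn this into a bound on $\kappa$ we use two elementary estimates, one local and one global.

\begin{lemma}\label{lemLength}
For all positive integers $q,j$ we have
\[ \dim_K K[[u,v]]/\big(u^{2q},v^q,(v^2-u^3)^j\big)\geq\frac{84qj-36j^2-q^2}{24}.\]
\end{lemma}
\begin{proof}
We may replace $K[[u,v]]$ by $K[u,v]$. Put $u=\xi^2$ and $v=\eta^3$. The ring $T=K[\xi,\eta]$ is free of rank six over $K[u,v]$. So six times the left hand side equals $\dim T/J$, where $J$ is generated by three binary forms without common factor, of degrees $(a_1,a_2,a_3)=(4q,3q,6j)$. There is a resolution
\[ 0\to T(-b_1)\oplus T(-b_2)\to\oplus_{i=1}^3T(-a_i)\to T\to T/J\to0.\]
The Hilbert series of $T/J$ is a polynomial. This gives $b_1+b_2=\sum a_i$ and
\[ \dim T/J=\frac12\Big(b_1^2+b_2^2-\sum a_i^2\Big)\geq\frac14\Big(\sum a_i\Big)^2-\frac12\sum a_i^2.\]
The last expression equals $(84qj-36j^2-q^2)/4$.
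\end{proof}

\begin{lemma}\label{lemBundle}
Let $\cE$ be a vector bundle of rank two on $\Ps^2$ with $c_1(\cE)=-c$. Let $m$ be the least integer with $H^0(\cE(m))\neq0$. Then
\[ \Delta:=c_1(\cE)^2-4c_2(\cE)\leq1+\max(0,c-2m)^2.\]
\end{lemma}
\begin{proof}
Twisting $\cE$ does not change $\Delta$. A nonzero section of $\cE(m)$ has finitely many zeros, by the minimality of $m$. Hence $c_2(\cE(m))\geq0$ and $\Delta\leq(c-2m)^2$. This settles the case $2m\leq c$.

Suppose that $2m>c$, and choose $n$ with $2n-c\in\{-2,-3\}$. Then both $n$ and $c-n-3$ are smaller than $m$. By Serre duality and $\cE^\vee\cong\cE(c)$ we get $H^0(\cE(n))=H^2(\cE(n))=0$. The Riemann--Roch theorem now gives
\[ 0\geq4\chi(\cE(n))=(2n-c+3)^2-1+\Delta.\qedhere\]
\end{proof}

\begin{proposition}\label{prpUpper}
Let $C$ be a cuspidal curve of degree $d$, possibly reducible, over a field of characteristic $p\geq5$. Then
\[ \kappa\leq\frac{1688}{5325}\,d^2<0.317\,d^2.\]
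\end{proposition}
\begin{proof}
The components of $C$ are cuspidal, and every cusp of $C$ is a cusp of one of them. Since $\sum d_i^2\leq(\sum d_i)^2$, we may assume that $C$ is irreducible and that $\kappa\geq1$.

Let $q$ be a power of $p$ and set $j=\lceil q/4\rceil$, $a=q(d-1)$ and $c=jd$. The forms $f_0^q,f_1^q,f^j$ define a zero-dimensional scheme $Z$, say of length $\ell$. Their syzygies form a vector bundle $\cE$ of rank two:
\[ 0\to\cE\to\cO^{\oplus2}\oplus\cO(a-c)\to\mathcal{I}_Z(a)\to0.\]
From this sequence we read off that $c_1(\cE)=-c$ and $c_2(\cE)=ac-\ell$.

A nonzero section of $\cE(m)$ yields a pair $A,B$ as in Proposition~\ref{prpGap}. So it can exist only if $c-2m\leq qd/60+d$. By Lemma~\ref{lemBundle},
\[ c^2-4ac+4\ell\leq1+\Big(\frac{qd}{60}+d\Big)^2.\]

At a cusp we have $f_0,f_1\in(u^2,v)$. As $q$ is a power of $p$, it follows that $f_0^q,f_1^q\in(u^{2q},v^q)$. Hence the ideal of $Z$ is contained in the ideal of Lemma~\ref{lemLength}, and
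\[ 4\ell\geq\frac{\kappa}{6}\,(84qj-36j^2-q^2).\]

We combine the last two inequalities, divide by $q^2$ and let $q$ tend to infinity. Since $j/q\to1/4$, we obtain
\[ \frac{71}{24}\,\kappa\leq d(d-1)-\frac{d^2}{16}+\frac{d^2}{3600}=\frac{211}{225}\,d^2-d.\]
It remains to note that $\frac{24}{71}\cdot\frac{211}{225}=\frac{1688}{5325}$.
\end{proof}

\section{Upper bound for $\rank\MW(\pi)$}\label{secBnd}
In characteristic zero we replace Proposition~\ref{prpUpper} by results of Langer \cite{Langer}. He attaches a local orbifold Euler number $e_{\orb}(P;D)$ to a point $P$ of a smooth complex surface and a $\Q$-divisor $D$ with coefficients in $[0,1]$. We use the following three facts.
\begin{enumerate}
\item[(a)] Let $C\subset\Ps^2$ be reduced of degree $d$. If $(\Ps^2,\alpha C)$ is log canonical and $\alpha d\geq3$, then
\[ \sum_P3\big(\alpha(\mu_P-1)+1-e_{\orb}(P;\alpha C)\big)\leq(3\alpha-\alpha^2)d^2-3\alpha d.\]
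Here $P$ runs over the singular points of $C$, and $\mu_P$ is the Milnor number \cite[(11.1.1)]{Langer}.
\item[(b)] If $(\C^2,D)$ is log canonical at $0$, then $e_{\orb}(0;D)\leq(1-\frac12\mult_0D)^2$ \cite[(0.2.3)]{Langer}.
\item[(c)] Let $\psi:(\C^2,0)\to(\C^2,0)$ be finite, with $K_{\C^2}+D'=\psi^*(K_{\C^2}+D)$. Then $e_{\orb}(0;D')=\deg\psi\cdot e_{\orb}(0;D)$ \cite[Corollary 3.7 and Section 7]{Langer}.
\end{enumerate}
For cuspidal curves the next statement is contained in \cite[Section 11]{Langer}.

\begin{proposition}\label{prpZero}
Suppose that $\chr K=0$, that $C$ has only simple singularities and that $d\geq9$. Then $\nu<\frac{64}{207}d^2$.
\end{proposition}
\begin{proof}
By the Lefschetz principle we may take $K=\C$. Simple singularities have log canonical threshold greater than $1/2$, so (a) applies with $\alpha=1/3$. Put $e_P=e_{\orb}(P;\frac13C)$ and $t_P=\mu_P+2-3e_P$. Then (a) reads
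\[ \sum_P t_P\leq\frac89d^2-d,\]
and it suffices to prove that $t_P\geq\frac{23}8n_P$ for all $P$.

By (b) we have $e_P\leq4/9$, so $t_P\geq\mu_P+2/3$. This is enough if $n_P=0$, if $P$ is of type $E_6$, or if $P$ is of type $A_{3n-1}$ with $n\geq3$. For type $A_{3n-1}$ with $n=1,2$ we apply (c) to the map $(U,V)=(u^{3n},v^2)$ and the divisor
\[ D=\Big(1-\frac1{3n}\Big)Z(U)+\frac12Z(V)+\frac13Z(V-U).\]
The support of $D$ consists of three lines and $\mult_0D<2$, so the pair $(\C^2,D)$ is log canonical. By (b) and (c),
\[ e_P\leq6n\Big(\frac1{12}+\frac1{6n}\Big)^2=\frac{(n+2)^2}{24n}.\]
Thus $t_P\geq23/8$ for $n=1$, and $t_P\geq6$ for $n=2$.
\end{proof}

\begin{theorem}\label{mainThm}
Let $K$ be an algebraically closed field with $\chr K\neq2,3$, and let $C=Z(f)$ be a reduced plane curve of degree $6k$ over $K$.
\begin{enumerate}
\item If every singular point of $C$ is a node or an ordinary cusp, then the elliptic threefold $y^2=x^3+f$ has Mordell-Weil rank at most $38$.
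\item If $\chr K=0$ and every singular point of $C$ is simple, then this rank is at most $24$. For $K=\C$, the exponent of $t^2-t+1$ in the Alexander polynomial of $C$ is then at most $12$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lemMaps} the rank is an even number $2r$. By Proposition~\ref{prpLower} we have $r/(r+1)\leq3\nu/d^2$.

Suppose that $\chr K\geq5$ and that $C$ is cuspidal. Then $\nu=\kappa$, and Proposition~\ref{prpUpper} gives
\[ \frac r{r+1}<0.951<\frac{20}{21}.\]
Hence $r\leq19$.

Suppose now that $\chr K=0$ and that the singularities are simple. For $k\geq2$, Proposition~\ref{prpZero} gives
\[ \frac r{r+1}<\frac{64}{69}<\frac{13}{14},\]
so $r\leq12$. For $k=1$ we use that a general polar curve meets $C$ at $P$ with multiplicity $\mu_P+\mult_PC-1\geq3n_P$. This gives $3\nu\leq30$ and $r\leq5$. The statement on the Alexander polynomial follows from the relation recalled in Section~\ref{secInt}.
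\end{proof}

\begin{remark}
The restriction to nodes and cusps in positive characteristic is used in an essential way in Lemma~\ref{lemJac}. We do not know whether the rank stays bounded in characteristic $p$ when all simple singularities are allowed. Nor do we know whether a cuspidal curve in characteristic $p$ can give a rank larger than $24$.
\end{remark}

\end{document}
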